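\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\be}{\beta}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\tw}{\tilde w}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
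\DeclareMathOperator{\capa}{cap}

\title{Existence and non-uniqueness for quasilinear parabolic systems beyond the duality pairing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Cauchy--Dirichlet problem for $u_t-\dv\A(x,t,\nabla u)=\dv F$, with $\A$ of $p$-Laplace growth, has a very weak solution with $\nabla u\in L^q$ for every $q$ in a fixed interval below $p$. The result covers systems and all $p\in(1,\infty)$. The nonlinearity is only measurable in $(x,t)$ and monotone in the gradient, the bounded domain only satisfies a capacity density condition, and the condition on the initial and boundary data is necessary as well as sufficient. Earlier results required $p>2n/(n+2)$, strong monotonicity, and either a homogeneous equation with zero initial values or smallness conditions on the coefficients and the boundary.

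We also show that \emph{uniqueness fails for every $q<p$}, already for the $p$-Laplacian with $p\neq2$ and zero boundary values. This holds for both the parabolic and the elliptic equation.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the problem
\begin{equation}\label{main}
\left\{\begin{array}{ll}
u_t-\dv\A(x,t,\nabla u)=\dv F&\text{in }\Om_T:=\Om\times(0,T),\\
u=g&\text{on }\pa_p\Om_T.
\end{array}\right.
\end{equation}
Here $u$ takes values in $\RR^N$, the field $\A$ grows like $|\xi|^{p-2}\xi$, and $\Om\subset\RR^n$ is bounded and may be rough. We consider data for which one can only expect $\nabla u\in L^q$ with $q=p-\be<p$. Such a \emph{very weak solution} cannot be used as a test function, so the theory of monotone operators does not apply. For small $\be$, the elliptic existence theory was developed in \cite{IS,AP,BS}. The parabolic problem has been solved only under additional restrictions, which we recall below. We remove those restrictions, and we show that the solutions are in general not unique.

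\subsection{Discussion about the a priori estimate}

Parabolic estimates below the natural exponent begin with Kinnunen and Lewis \cite{KL}, who adapted the Lipschitz truncation of \cite{AF,Le93}. Estimates up to the boundary, for $p>2n/(n+2)$ and square integrable solutions, were proved in \cite{AB1,AB2,ABK1,ABK2}.

We start from an inequality in which the nonlinearity does not appear. Let $w_t=\dv H$ with $w=0$ on $\pa_p\Om_T$, and put $f=\max\{|\nabla w|,|H|^{1/(p-1)}\}$. Then, for some $s<p$ and all $\la>0$,
\begin{equation}\label{intro-level}
\iint_{\{f<\la\}}\ip{H}{\nabla w}\,dz\le C\la^{p-s}\iint_{\{f\ge\la\}}f^s\,dz .
\end{equation}
The proof uses the truncation of \cite{KL}, in the form for arbitrary pairs $(w,H)$ given in \cite{DRW,DSSV}. Integrating over $\la$, as in \cite{Le93,KL}, gives Theorem \ref{thm-apriori} for all $p>1$. The feature of \eqref{intro-level} that matters for existence is that it contains no maximal function and no norm of $w$. It depends only on the joint distribution of $\nabla w$ and $H$.

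\subsection{Discussion about existence}

Three earlier results are closest to ours.
\begin{itemize}
\item Adimurthi, Byun and Kim \cite{ABK1} treat $N=1$, $p>2n/(n+2)$, $F=0$ and zero initial values, for strongly monotone $\A$ on domains with uniformly $p$-thick complement. They impose an extra condition on $g_t$ and assume that $g$ admits a suitable approximating sequence.
\item In \cite{ABK2} the same authors allow $F\neq0$, again for $N=1$ and $p>2n/(n+2)$. There $\A$ must be strongly monotone and differentiable in the gradient, with small mean oscillation in $x$, and $\Om$ must be sufficiently flat in the sense of Reifenberg.
\item Bul\'\i\v cek, Burczak and Schwarzacher \cite{BBS} treat systems on $C^1$ domains for all $q>1$, but only for $p=2$ and $\A$ asymptotically linear at infinity.
\end{itemize}
Theorem \ref{thm-exist} gives existence for small $\be$ with none of these additional assumptions.

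The difficulty is to identify the weak limit of $\A(\cdot,\nabla u_j)$ for approximate solutions $u_j$ that are bounded only in $L^q(0,T;W^{1,q})$. This is done through local higher integrability in \cite{ABK1}, and through weighted estimates in \cite{BBS,ABK2}. We show instead that \eqref{intro-level} is inherited by the Young measure of the sequence at almost every point. At a fixed point the data are constants, so the argument behind the a priori estimate shows that the Young measure has a finite moment of order $p$. The duality pairing is thus restored pointwise, and Minty's argument applies. The combination of Young measures with a div--curl inequality comes from \cite{DHM,Hun}. The new step is the gain of integrability for the measure.

\subsection{Discussion about uniqueness}

For the elliptic $p$-Laplacian, uniqueness is known in spaces only logarithmically larger than $W^{1,p}_0$: in the grand Sobolev space \cite{GIS}, and for gradients in $L^p\log^{-\alpha}L$ with $\alpha\le p/|p-2|$ \cite{FGM}. At the other end of the scale, Colombo and Tione \cite{CT} constructed $p$-harmonic functions of infinite energy in $W^{1,q}$ for $q$ slightly above $\max\{1,p-1\}$; see also \cite{Sch,Vin}. Examples of that kind cannot exist for $q$ near $p$, by \cite{IS,Le93}. To our knowledge, uniqueness for the inhomogeneous equation with $q$ near $p$ has remained open.

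Theorem \ref{thm-nonunique} answers this question negatively for every $q<p$ and every $p\ne2$. The difference of two solutions satisfies an equation whose coefficient behaves like $(|\nabla u_1|+|\nabla u_2|)^{p-2}$. Since we may choose the right-hand side, we can give this coefficient arbitrarily high contrast. We do so with a staircase laminate of the type introduced for linear isotropic equations in \cite{Far,AFS}.

\subsection{Outline of the paper}

Section \ref{sec2} fixes the assumptions, Section \ref{sec3} states the results, and Section \ref{sec4} lists standard tools. The a priori estimate is proved in Section \ref{sec5}. Weak limits are identified in Section \ref{sec6}, and existence follows in Section \ref{sec7}. Section \ref{sec8} contains the counterexamples.

\section{Preliminaries}\label{sec2}

Throughout, $n\ge2$, $N\ge1$, $1<p<\infty$, $0<T<\infty$ and $\MM=\RR^{N\times n}$.

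\subsection{The capacity density condition}

For a compact subset $K$ of a ball $B$, let $\capa_p(K,B)$ be the infimum of $\int|\nabla\phi|^p\,dx$ over $\phi\in C_c^\infty(B)$ with $\phi\ge\chi_K$. We assume that $\Om$ is bounded and open, and that its complement is \emph{uniformly $p$-thick}: for some $b_0,r_0>0$,
\[
\capa_p\big(\overline{B_r(y)}\setminus\Om,B_{2r}(y)\big)\ge b_0\capa_p\big(\overline{B_r(y)},B_{2r}(y)\big)\qquad(y\in\pa\Om,\ 0<r\le r_0).
\]
This is automatic if $p>n$. Since $\Om$ is bounded, the inequality extends to all $r>0$ with a constant that also depends on $\diam\Om/r_0$.

By \cite{Le88}, the complement is uniformly $s$-thick for some $s<p$. Maz'ya's inequality \cite[Sec.~10.1.2]{Maz} then gives, for functions extended by zero,
\begin{equation}\label{poinc}
\fint_{B_r(y)}|\phi|\,dx\le c_P\,r\Big(\fint_{B_{2r}(y)}|\nabla\phi|^s\,dx\Big)^{1/s}\qquad(y\in\pa\Om,\ r>0,\ \phi\in W_0^{1,s}(\Om)).
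\end{equation}
Increasing $s$ if necessary, we fix it so that
\[
\max\{1,p-1\}<s<p .
\]
Inequality \eqref{poinc} implies the pointwise Hardy inequality $|\phi|\le C\dist(\cdot,\pa\Om)(M|\nabla\phi|^s)^{1/s}$, where $M$ is the Hardy--Littlewood maximal operator; see \cite{Haj}. By the maximal theorem and a cut-off near $\pa\Om$,
\begin{equation}\label{hardy}
\phi\in W^{1,s}_0(\Om),\quad\nabla\phi\in L^\vt(\Om),\quad s<\vt<\infty\quad\Longrightarrow\quad\phi\in W_0^{1,\vt}(\Om).
\end{equation}

\subsection{Structural assumptions}

Write $z=(x,t)$. The map $\A:\Om_T\times\MM\to\MM$ is a Carath\'eodory function. There are constants $0<\Lambda_0\le\Lambda_1$ and a measurable function $h\ge0$ such that, for a.e.\ $z$ and all $\xi,\zeta\in\MM$,
\begin{gather}
\ip{\A(z,\xi)}{\xi}\ge\Lambda_0|\xi|^p-h(z)^p,\qquad|\A(z,\xi)|\le\Lambda_1|\xi|^{p-1}+h(z)^{p-1},\label{growth}\\
\ip{\A(z,\xi)-\A(z,\zeta)}{\xi-\zeta}\ge0.\label{mono}
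\end{gather}
We call $\A$ \emph{strictly monotone} if \eqref{mono} is strict for $\xi\neq\zeta$.

\subsection{Function spaces}

For $s<q\le p$, let $\W^q$ be the set of $g\in L^q(0,T;W^{1,q}(\Om;\RR^N))$ such that
\[
g_t=\dv G\quad\text{in }\mathcal D'(\Om_T)\qquad\text{for some }G\in L^{\frac q{p-1}}(\Om_T;\MM).
\]
For $\phi\in C_c^\infty(\Om)$, the function $t\mapsto\int g\cdot\phi\,dx$ is absolutely continuous, so $g(0)$ is a well defined distribution. This way of describing the data is taken from \cite{BBS}.

We shall use the operator
\[
\I\psi(x)=\Big(\int_{-\infty}^{x_1}(\chi_\Om\psi)(\tau,x_2,\dots,x_n)\,d\tau\Big)\otimes e_1 .
\]
It is bounded on $L^\vt(\Om)$ for $1\le\vt\le\infty$, and $\dv\I\psi=\psi$ in $\Om$. In particular, the condition on $g_t$ says exactly that $g_t\in L^{\frac q{p-1}}(0,T;W^{-1,\frac q{p-1}}(\Om))$.

\subsection{Notion of solution}

\begin{definition}
A pair $(w,H)$ with $w\in L^s(0,T;W_0^{1,s}(\Om;\RR^N))$ and $H\in L^1(\Om_T;\MM)$ is \emph{admissible} if $w_t=\dv H$ and $w(0)=0$, that is,
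\[
\iint_{\Om_T}w\cdot\varphi_t\,dz=\iint_{\Om_T}\ip H{\nabla\varphi}\,dz\qquad\text{for all }\varphi\in C_c^\infty(\Om\times(-\infty,T);\RR^N).
\]
\end{definition}

\begin{definition}
Let $s<q\le p$, $h\in L^q$, $F\in L^{q/(p-1)}$ and $g\in\W^q$. A function $u\in g+L^q(0,T;W_0^{1,q}(\Om;\RR^N))$ is a \emph{very weak solution} of \eqref{main} if the pair $(u-g,\ \A(\cdot,\nabla u)+F-G)$ is admissible. Equivalently, the equation holds in $\mathcal D'(\Om_T)$ and $u(0)=g(0)$.
\end{definition}

\subsection{Notation}

By \emph{data} we mean $n,N,p,\Lambda_0,\Lambda_1,b_0$ and $\diam\Om/r_0$. Outside Section \ref{sec8}, constants $C$ depend only on the data unless indicated otherwise. In particular, they do not depend on $T$.

A \emph{cylinder} of radius $r$ is a set $Q=B\times I=B_r(x)\times(t-r^2,t+r^2)$, and $\alpha Q$ is the concentric cylinder of radius $\alpha r$. The mean of $w$ over $Q$ is $(w)_Q$. For $P,H\in\MM$ we put
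\[
f(P,H)=\max\{|P|,|H|^{1/(p-1)}\},
\]
so that $|\ip HP|\le f(P,H)^p$.

\section{Main Theorems}\label{sec3}

We begin with the a priori estimate, which does not use \eqref{mono}.

\begin{theorem}\label{thm-apriori}
There is $\be_0\in(0,p-s)$, depending only on the data, with the following property. Let $p-\be_0<q\le\vt\le p$, $h\in L^\vt(\Om_T)$, $F\in L^{\vt/(p-1)}(\Om_T)$ and $g\in\W^\vt$, with $g_t=\dv G$ and $G\in L^{\vt/(p-1)}(\Om_T)$. Then every very weak solution $u\in L^q(0,T;W^{1,q}(\Om))$ of \eqref{main} satisfies $u-g\in L^\vt(0,T;W^{1,\vt}_0(\Om))$ and
\begin{equation}\label{apriori}
\iint_{\Om_T}|\nabla u|^\vt\,dz\le C\iint_{\Om_T}\Big(|\nabla g|^\vt+|F-G|^{\frac\vt{p-1}}+h^\vt\Big)\,dz .
\end{equation}
\end{theorem}

The main result is the following existence theorem. The number $\be_0$ is the same as above.

\begin{theorem}\label{thm-exist}
Let $1<p<\infty$ and $p-\be_0<q<p$. Assume \eqref{growth} and \eqref{mono} with $h\in L^q(\Om_T)$.
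\begin{enumerate}
\item[(i)] For every $F\in L^{q/(p-1)}(\Om_T;\MM)$ and every $g\in\W^q$, problem \eqref{main} has a very weak solution $u\in\W^q$. It satisfies \eqref{apriori} with $\vt=q$.
\item[(ii)] Let $u_j$ be very weak solutions with data $F_j$ and $g_j$, where $\pa_tg_j=\dv G_j$. Suppose that $g_j\to g$ in $L^q(0,T;W^{1,q}(\Om))$, and that $F_j\to F$ and $G_j\to G$ in $L^{q/(p-1)}(\Om_T)$. Then a subsequence of $u_j$ converges weakly in $L^q(0,T;W^{1,q}(\Om))$ to a very weak solution with data $F$ and $g$. The convergence is strong if $\A$ is strictly monotone.
\end{enumerate}
\end{theorem}

Any distributional solution in $L^q(0,T;W^{1,q}(\Om))$ belongs to $\W^q$, by \eqref{growth}. Hence the class of initial and boundary values in (i) cannot be enlarged. The initial values can be described explicitly.

\begin{corollary}\label{cor-initial}
Let $\A$, $q=p-\be$ and $F$ be as in Theorem \ref{thm-exist}. A distribution $u_0$ with compact support in $\Om$ is the initial value of a very weak solution $u\in L^q(0,T;W_0^{1,q}(\Om))$ if and only if
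\[
u_0\in B^{-\frac{\be}{2-\be}}_{2-\be,\,2-\be}(\RR^n)+W^{1,q}(\RR^n).
\]
In particular, every $u_0\in L^{2-\be}(\Om)$ with compact support is attained.
\end{corollary}

Thus solutions need not belong to $C([0,T];L^2(\Om))$, and square integrability is neither assumed nor asserted in this paper. We do not determine the optimal value of $\be_0$.

Our last theorem shows that uniqueness cannot be added to Theorem \ref{thm-exist}, however close $q$ is to $p$. Intersections over $q<p$ are taken over $\max\{1,p-1\}<q<p$.

\begin{theorem}\label{thm-nonunique}
Let $p\ne2$, $N=1$ and $\A(z,\xi)=|\xi|^{p-2}\xi$.
\begin{enumerate}
\item[(i)] There is $F\in\bigcap_{q<p}L^{q/(p-1)}(\Om_T;\RR^n)$ for which \eqref{main} with $g=0$ has two different very weak solutions in $\bigcap_{q<p}L^q(0,T;W_0^{1,q}(\Om))$.
\item[(ii)] On every nonempty bounded open set $\Om\subset\RR^n$ there are two different functions $V_1,V_2\in\bigcap_{q<p}W_0^{1,q}(\Om)$ with $\Delta_pV_1=\Delta_pV_2$ in $\mathcal D'(\Om)$.
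\end{enumerate}
\end{theorem}

\begin{remark}
The case $p=2$ is a true exception. If $p=2$ and $\A$ is Lipschitz and strongly monotone in $\xi$, then the difference of two solutions solves a problem of the form \eqref{main} with $h$, $F$ and $g$ equal to zero. It vanishes by Theorem \ref{thm-apriori} when $q$ is close to $2$.
\end{remark}

\begin{remark}
Each $V_i$ in (ii) is a limit in $W_0^{1,q}$ of test functions, and their $p$-Laplacians converge to $\Delta_pV_i$ in $W^{-1,q/(p-1)}$. Hence uniqueness also fails among solutions obtained by approximation. In particular, the inverse of $\Delta_p:W_0^{1,p}\to W^{-1,p'}$ has no continuous extension $W^{-1,q/(p-1)}\to W_0^{1,q}$ for any $q<p$.
\end{remark}

\section{Some well known lemmas}\label{sec4}

The first lemma is the parabolic Whitney covering; see \cite[Lemma 3.1]{DRW}.

\begin{lemma}\label{whitney}
For every bounded open set $O\subset\RR^{n+1}$ there are cylinders $Q_i=B_i\times I_i$ of radius $r_i$ and nonnegative functions $\Psi_i\in C_c^\infty(Q_i)$ such that:
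\begin{enumerate}
\item[(W1)] $Q_i\subset O$ and $32Q_i\not\subset O$;
\item[(W2)] if $Q_i\cap Q_j\neq\emptyset$ then $r_j\le2r_i$, and each $Q_i$ meets at most $C(n)$ of the $Q_j$;
\item[(W3)] $\sum_i\Psi_i=\chi_O$ and $r_i|\nabla\Psi_i|+r_i^2|\pa_t\Psi_i|\le C(n)$.
\end{enumerate}
In particular, $\sum_i|Q_i|\le C(n)|O|$.
\end{lemma}

We next recall the basic properties of Young measures; see \cite[Section 3]{Mul}.

\begin{lemma}\label{young}
A sequence $Z_j$ bounded in $L^1(\Om_T;\RR^d)$ has a subsequence that generates a Young measure, that is, a family $(\nu_z)$ of probability measures on $\RR^d$. Along this subsequence the following hold.
\begin{enumerate}
\item[(Y1)] If $\Theta$ is lower semicontinuous and the negative parts of $\Theta(Z_j)$ are equi-integrable, then $\iint\int\Theta\,d\nu_z\,dz\le\liminf\iint\Theta(Z_j)\,dz$.
\item[(Y2)] If $Z_j\rightharpoonup Z$ in $L^1$, then $Z(z)$ is the barycentre of $\nu_z$ for a.e.\ $z$.
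\item[(Y3)] If $\Theta$ is a Carath\'eodory map and $Z_j'-\Theta(\cdot,Z_j)\to0$ in measure, then $Z_j'$ generates the image of $\nu_z$ under $\Theta(z,\cdot)$.
\item[(Y4)] If $\nu_z=\delta_{Z(z)}$ for a.e.\ $z$, then $Z_j\to Z$ in measure.
\end{enumerate}
\end{lemma}

The third lemma is the classical existence result \cite[Chapter 2, \S1]{Lions}. It holds for all $p>1$, since one may work in the space $W_0^{1,p}\cap L^2$.

\begin{lemma}\label{lions}
Let $\B$ be a monotone Carath\'eodory map satisfying bounds of the form \eqref{growth} with bounded $h$. Then there is $w\in C([0,T];L^2(\Om))\cap L^p(0,T;W_0^{1,p}(\Om))$ such that $(w,\B(\cdot,\nabla w))$ is admissible and
\begin{equation}\label{energy}
\iint_{\Om_T}\ip{\B(z,\nabla w)}{\nabla w}\,dz=-\tfrac12\|w(T)\|_{L^2(\Om)}^2\le0 .
\end{equation}
\end{lemma}

Finally, we record coercivity in the form in which it will be used.

\begin{lemma}\label{algebra}
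There are $c_1,c_2\ge1$, depending only on $p,\Lambda_0,\Lambda_1$, with the following property. Let \eqref{growth} hold at $z$, and let $\xi,\xi_0,H_0\in\MM$. Put $P=\xi-\xi_0$, $H=\A(z,\xi)-H_0$ and $f=f(P,H)$. If $\Xi\ge h(z)+|\xi_0|+|H_0|^{1/(p-1)}$, then
\begin{equation}\label{coercive}
f^p\le c_1\ip HP+c_2\min\{f,\Xi\}^p .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{growth} and Young's inequality, $f\le C(|\xi|+\Xi)$ and $\ip HP\ge\frac{\Lambda_0}2|\xi|^p-C\Xi^p$. Hence $f^p\le c_1\ip HP+C\Xi^p$. Since $\ip HP\ge-f^p$, we also have $f^p\le c_1\ip HP+(1+c_1)f^p$.
\end{proof}

\section{A priori estimates}\label{sec5}

For $\la>0$ and a constant $C_1\ge1$, define
\[
\Phi_\la(P,H)=\begin{cases}\ip HP&\text{if }f(P,H)<\la,\\-C_1\big(\la^{p-s}|P|^s+\la|H|\big)&\text{if }f(P,H)\ge\la.\end{cases}
\]
On $\{f=\la\}$ the second expression is at most $-\la^p\le\ip HP$. Therefore $\Phi_\la$ is lower semicontinuous. It is also left continuous in $\la$, and
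\begin{equation}\label{Phi-bounds}
|\Phi_\la|\le\la^p+C_1\big(\la^{p-s}|P|^s+\la|H|\big),\qquad|\Phi_\la|\le2C_1f^p .
\end{equation}
The following proposition is the precise form of \eqref{intro-level}.

\begin{proposition}\label{level}
The constant $C_1$ can be chosen, depending only on $n,N,s,c_P$, so that
\[
\iint_{\Om_T}\Phi_\la(\nabla w,H)\,dz\le0
\]
for every $T>0$, every admissible pair $(w,H)$ and every $\la>0$.
\end{proposition}

\subsection{Reduction to smooth functions}

The pair $\la^{-1}w(x,\la^{2-p}t)$, $\la^{1-p}H(x,\la^{2-p}t)$ is admissible on a rescaled time interval, and $\Phi_\la(P,H)=\la^p\Phi_1(\la^{-1}P,\la^{1-p}H)$. So we may take $\la=1$. Put
\[
\Gamma(P,H)=(|P|^s+|H|)\chi_{\{f(P,H)\ge1\}} .
\]
It suffices to prove the following statement.

\medskip\noindent
\emph{Let $w\in C_c^\infty(\Om\times\RR;\RR^N)$, let $H\in L^1(\Om\times\RR;\MM)$ have bounded support, and suppose that $w_t=\dv H$ in $\Om\times\RR$. Then, with $f=f(\nabla w,H)$,}
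\begin{equation}\label{smooth}
\iint_{\{t<T\}\cap\{f<1\}}\ip H{\nabla w}\,dz-C\iint_{\Om\times\RR}\Gamma(\nabla w,H)\,dz\le0 .
\end{equation}

To see this, let $(w,H)$ be admissible. Extend it by zero for $t<0$, and by $(w(2T-t),-H(2T-t))$ for $t>T$. Then $w_t=\dv H$ in $\Om\times\RR$.

Choose $\hat w_j\in C_c^\infty(\Om\times(0,2T))$ converging to $w$ in $L^s(\RR;W_0^{1,s})$, and let the superscript $\ve$ denote mollification in time. The pairs
\[
\hat w_j^\ve,\qquad H^\ve+\I\big(\pa_t(\hat w_j-w)^\ve\big)
\]
satisfy the hypotheses of \eqref{smooth}. Let $j\to\infty$ and then $\ve\to0$. Along a diagonal sequence, their gradients and fluxes converge to $(\nabla w,H)$ in $L^s\times L^1$ and almost everywhere, and their supports stay in a fixed bounded set.

If $C\ge1$, the combined integrand in \eqref{smooth} is a lower semicontinuous function of $(\nabla w,H)$, bounded below by $-1-C(|\nabla w|^s+|H|)$. By Fatou's lemma, \eqref{smooth} holds for the extended pair. The integral of $\Gamma$ over $\Om\times\RR$ is twice its integral over $\Om_T$, so Proposition \ref{level} follows with $C_1=2C$.

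\subsection{Construction of the test function}

Let $(w,H)$ be as in \eqref{smooth}, extended by zero outside $\Om\times\RR$, and write $\Gamma=\Gamma(\nabla w,H)$. Let $O$ be the union of all cylinders $Q$ with $(\Gamma)_Q>\frac12$. This set is open and bounded. By Lebesgue's theorem it contains $\{f\ge1\}$ up to a null set, and the weak type estimate for the parabolic maximal function gives
\begin{equation}\label{weak-type}
|O|\le C\iint\Gamma\,dz .
\end{equation}
Apply Lemma \ref{whitney} to $O$. Since $|\nabla w|^s+|H|\le2+\Gamma$, property (W1) gives
\begin{equation}\label{averages}
\big(|\nabla w|^s+|H|\big)_{32Q_i}\le3 .
\end{equation}
Set $w_i=(w)_{Q_i}$ if $B_i\subset\Om$, and $w_i=0$ otherwise. Define
\[
v_i=\Psi_i(w-w_i),\qquad v=\sum_iv_i,\qquad\tw=w-v .
\]
In both cases $v_i\in C_c^\infty(\Om\times\RR)$. Moreover, $\tw=w$ outside $O$ and $\tw=\sum_j\Psi_jw_j$ in $O$.

\subsection{Bounds on the test function}

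\begin{lemma}\label{bounds}
For every $i$ we have $(|w-w_i|)_{Q_i}\le Cr_i$. Moreover, in $Q_i$,
\[
|\tw-w_i|\le Cr_i,\qquad|\nabla\tw|\le C,\qquad|\pa_t\tw|\le C/r_i .
\]
\end{lemma}

\begin{proof}
Let $Q_j$ meet $Q_i$. Then $Q_j\subset5Q_i$ and $r_j\ge r_i/2$. We claim that
\begin{equation}\label{osc}
(|w-w_j|)_{5Q_i}\le Cr_i .
\end{equation}

Suppose first that $5B_i\subset\Om$, so that $w_j=(w)_{Q_j}$. Take $\mu\in C_c^\infty(5B_i)$ with $\int\mu\,dx=1$ and $|\mu|+r_i|\nabla\mu|\le Cr_i^{-n}$. By the equation, the oscillation of $t\mapsto\int w\mu\,dx$ over the time interval of $5Q_i$ is at most $Cr_i(|H|)_{5Q_i}$. Poincar\'e's inequality on time slices and \eqref{averages} then give
\[
\big(|w-(w)_{5Q_i}|\big)_{5Q_i}\le Cr_i(|\nabla w|+|H|)_{5Q_i}\le Cr_i ,
\]
and \eqref{osc} follows.

If $5B_i$ does not meet $\Om$, the claim is trivial. In the remaining case $5B_i$ contains a point $y\in\pa\Om$. Then $5B_i\subset B_{10r_i}(y)$ and $B_{20r_i}(y)\subset32B_i$. By \eqref{poinc} and \eqref{averages}, $(|w|)_{5Q_i}\le Cr_i$. Hence also $|w_j|\le Cr_i$, and \eqref{osc} holds.

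Taking $j=i$ in \eqref{osc} gives the first assertion. Also, \eqref{osc} yields $|w_i-w_j|\le Cr_i$. Since $\tw-w_i=\sum_j\Psi_j(w_j-w_i)$ in $Q_i$, the other bounds follow from (W2) and (W3).
\end{proof}

\subsection{Two estimates for the test function}

The first estimate controls the final time slice. Estimates of this kind go back to \cite{KL}.

\begin{lemma}\label{slice}
We have $\displaystyle\int_{\RR^n}\big(\tfrac12|\tw|^2+v\cdot\tw\big)(x,T)\,dx\ge-C|O|$.
\end{lemma}

\begin{proof}
Fix $i$ with $T\in I_i$. The function $\Psi_i\tw$ is smooth, with compact support in $Q_i\cap(\Om\times\RR)$. Testing the equation $(w-w_i)_t=\dv H$ with it gives
\[
\int(v_i\cdot\tw)(x,T)\,dx=\iint_{\{t<T\}}\Big((w-w_i)\cdot\pa_t(\Psi_i\tw)-\ip H{\nabla(\Psi_i\tw)}\Big)\,dz .
\]
By Lemma \ref{bounds}, $r_i|\nabla(\Psi_i\tw)|+r_i^2|\pa_t(\Psi_i\tw)|\le C(|w_i|+r_i)$, and $|w_i|\le|\tw(x,T)|+Cr_i$ for $x\in B_i$. Using also \eqref{averages} and the first assertion of Lemma \ref{bounds}, we find for any $\delta\in(0,1)$
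\[
\Big|\int(v_i\cdot\tw)(x,T)\,dx\Big|\le C(|w_i|+r_i)\,r_i^{n+1}\le\delta\int_{B_i}|\tw(x,T)|^2\,dx+\frac C\delta|Q_i| .
\]
The balls $B_i$ with $T\in I_i$ have bounded overlap. Sum over these $i$ and choose $\delta$ small.
\end{proof}

\begin{lemma}\label{good-set}
We have $\displaystyle\iint_{\{t<T\}\setminus O}\ip H{\nabla w}\,dz\le C|O|$.
\end{lemma}

\begin{proof}
Let $v^J=\sum_{j\le J}v_j$ and $w^J=w-v^J\in C_c^\infty(\Om\times\RR)$. Then
\[
w_t\cdot w^J=\pa_t\big(\tfrac12|w^J|^2+v^J\cdot w^J\big)-v^J\cdot\pa_tw^J .
\]
Testing the equation with $w^J$ therefore gives
\begin{equation}\label{identity}
\iint_{\{t<T\}}\ip H{\nabla w^J}\,dz+\int\big(\tfrac12|w^J|^2+v^J\cdot w^J\big)(x,T)\,dx=\iint_{\{t<T\}}v^J\cdot\pa_tw^J\,dz .
\end{equation}
The function $w$ is smooth and vanishes outside $\Om\times\RR$, and the radii $r_j$ are bounded. Hence $|w-w_j|\le C_wr_j$ in $Q_j$, where $C_w$ may depend on the pair $(w,H)$ but not on $j$. It follows that, in $Q_i$ and uniformly in $J$,
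\[
|v^J|\le C_wr_i,\qquad|\nabla w^J|\le C_w,\qquad|\pa_tw^J|\le C_w/r_i .
\]
Outside $O$, both $v^J$ and $\nabla v^J$ vanish. We may thus let $J\to\infty$ in \eqref{identity} by dominated convergence. Together with Lemma \ref{slice}, this yields
\[
\iint_{\{t<T\}\setminus O}\ip H{\nabla w}\,dz\le C|O|+\iint_O\big(|v||\pa_t\tw|+|H||\nabla\tw|\big)\,dz .
\]
By Lemma \ref{bounds} and \eqref{averages}, the last integral is at most
\[
C\sum_i\iint_{Q_i}\Big(\frac{|w-w_i|}{r_i}+|H|\Big)\,dz\le C\sum_i|Q_i|\le C|O| .\qedhere
\]
\end{proof}

Up to a null set, $\{f<1\}$ is the union of $\RR^{n+1}\setminus O$ and $O\cap\{f<1\}$. On the second set $|\ip H{\nabla w}|\le1$. Hence Lemma \ref{good-set} and \eqref{weak-type} give \eqref{smooth}, and Proposition \ref{level} is proved.

\subsection{Integration over the levels}

With $C_1$ from Proposition \ref{level} and $c_1$ from Lemma \ref{algebra}, we fix
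\[
\be_0=\frac{p-s}{8c_1C_1}.
\]
The next lemma is stated for a general measure. It will be applied both to Lebesgue measure and to Young measures.

\begin{lemma}\label{integrate}
Let $q=p-\be$ with $0<\be<\be_0$. Let $\mu$ be a finite measure, let $P,H$ be measurable $\MM$-valued functions with $f=f(P,H)\in L^q(\mu)$, and let $\Xi\ge0$ be measurable. Suppose that \eqref{coercive} holds $\mu$-a.e., and that $\int\Phi_\la(P,H)\,d\mu\le0$ for all $\la>0$. Then, with $\psi_L(\tau)=\min\{\tau^q,L^{-\be}\tau^p\}$,
\begin{equation}\label{psiL}
\int\psi_L(f)\,d\mu\le2c_2\int\psi_L(\Xi)\,d\mu\qquad\text{for all }L>0 .
\end{equation}
Consequently, $\int f^\vt\,d\mu\le2c_2\int\Xi^\vt\,d\mu$ for all $\vt\in[q,p]$.
\end{lemma}

\begin{proof}
Since $s>p-1$, we have $\la|H|\le\la^{p-s}f^s$ on $\{f\ge\la\}$. The hypotheses therefore give
\[
\int_{\{f<\la\}}f^p\,d\mu\le2c_1C_1\la^{p-s}\int_{\{f\ge\la\}}f^s\,d\mu+c_2\int_{\{f<\la\}}\min\{f,\Xi\}^p\,d\mu .
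\]
Multiply by $\be\la^{-1-\be}$ and integrate over $\la>L$. Since $\psi_L(\tau)=\tau^p\max\{\tau,L\}^{-\be}$, Fubini's theorem yields
\[
\int\psi_L(f)\,d\mu\le\frac{2c_1C_1\be}{q-s}\int_{\{f\ge L\}}f^q\,d\mu+c_2\int\min\{f,\Xi\}^p\max\{f,L\}^{-\be}\,d\mu .
\]
The last integrand is at most $\psi_L(\min\{f,\Xi\})\le\psi_L(\Xi)$. By the choice of $\be_0$, we have $q-s\ge(p-s)/2$ and $2c_1C_1\be/(q-s)\le\frac12$. The first integral on the right is finite and at most $\int\psi_L(f)\,d\mu$, so it can be absorbed. This proves \eqref{psiL}.

For $\vt=q$, let $L\to0$. For $\vt=p$, multiply by $L^\be$ and let $L\to\infty$. For $q<\vt<p$, use
\[
\int_0^\infty L^{\vt-q-1}\psi_L(\tau)\,dL=\Big(\frac1{\vt-q}+\frac1{p-\vt}\Big)\tau^\vt .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm-apriori}}

We may assume that $q<p$. Put
\begin{equation}\label{Xi}
\Xi=h+|\nabla g|+|F-G|^{1/(p-1)} .
\end{equation}
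The pair $w=u-g$, $H=\A(\cdot,\nabla u)+F-G$ is admissible, and $f(\nabla w,H)\in L^q(\Om_T)$. Lemma \ref{algebra}, with $\xi=\nabla u$, $\xi_0=\nabla g$ and $H_0=G-F$, gives \eqref{coercive}. By Proposition \ref{level} and Lemma \ref{integrate},
\[
\iint_{\Om_T}|\nabla w|^\vt\,dz\le2c_2\iint_{\Om_T}\Xi^\vt\,dz .
\]
This gives \eqref{apriori}, and $w\in L^\vt(0,T;W_0^{1,\vt})$ by \eqref{hardy}.\qed

\section{Identification of weak limits}\label{sec6}

The result of this section is local, and no boundary conditions are imposed.

\begin{proposition}\label{closure}
Let $p-\be_0<q<p$, and assume \eqref{growth} and \eqref{mono} with $h\in L^q(\Om_T)$. Suppose that
\[
u_j\rightharpoonup u\ \text{ in }L^q(0,T;W^{1,q}(\Om)),\qquad H_j\rightharpoonup H\ \text{ in }L^{\frac q{p-1}}(\Om_T),\qquad\pa_tu_j=\dv H_j\ \text{ in }\Om_T,
\]
and that $H_j-\A(\cdot,\nabla u_j)\to F$ in measure. Then $H=\A(\cdot,\nabla u)+F$. If $\A$ is strictly monotone, then $\nabla u_j\to\nabla u$ in measure along a subsequence.
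\end{proposition}

\begin{proof}
Pass to a subsequence for which $\nabla u_j$ generates a Young measure $\nu_z$. Put $y_j=u_j-u$ and $K_j=H_j-H$, so that $\pa_ty_j=\dv K_j$. By (Y3), the sequence $(\nabla y_j,K_j)$ generates the image $\pi_z$ of $\nu_z$ under the map
\begin{equation}\label{push}
\xi\longmapsto(P,K)=\big(\xi-\nabla u(z),\ \A(z,\xi)-\bar\A(z)\big),\qquad\text{where }\bar\A:=H-F .
\end{equation}
By (Y2), $\pi_z$ has barycentre zero. By (Y1), $\iint\int f(P,K)^q\,d\pi_z\,dz<\infty$.

\medskip\noindent\textbf{Step 1: localization.}
Fix $\eta\in C_c^\infty(\Om_T)$ with $0\le\eta\le1$. We construct admissible pairs that are close to $(\eta y_j,\eta K_j)$.

By the Aubin--Lions--Simon lemma \cite[Corollary 4]{Sim}, $y_j\to0$ in $L^q$ on the support of $\eta$. We have
\[
\pa_t(\eta y_j)=\dv(\eta K_j)+e_j,\qquad e_j:=y_j\eta_t-K_j\nabla\eta\rightharpoonup0\quad\text{in }L^1(\Om_T).
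\]
Let $\varrho_\delta$ be a standard mollifier in $x$, with $\delta$ smaller than the distance from the support of $\eta$ to $\pa\Om\times\RR$. Define
\[
\zeta_j(x,t)=\int_0^t(\varrho_\delta*e_j)(x,\tau)\,d\tau,\qquad
R_j(x,t)=\int_{\RR^n}\int_0^1\varrho_\delta(x')\,e_j(x-\theta x',t)\otimes x'\,d\theta\,dx' .
\]
Then $e_j=\pa_t\zeta_j+\dv R_j$ and $\|R_j\|_{L^1}\le\delta\|e_j\|_{L^1}$. For fixed $\delta$, the functions $\nabla\zeta_j$ are uniformly bounded and tend to zero pointwise. Letting $\delta=\delta_j\to0$ slowly enough, we obtain $\nabla\zeta_j\to0$ in $L^s$ and $R_j\to0$ in $L^1$.

The pairs $(\eta y_j-\zeta_j,\ \eta K_j+R_j)$ are admissible. Their gradients differ from $\eta\nabla y_j$ by terms tending to zero in $L^s$, and their fluxes differ from $\eta K_j$ by terms tending to zero in $L^1$. By (Y3), they generate the image of $\pi_z$ under multiplication by $\eta(z)$.

\medskip\noindent\textbf{Step 2: the level inequality for $\pi_z$.}
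Since $s<q$ and $q/(p-1)>1$, the first bound in \eqref{Phi-bounds} shows that $\Phi_\la$ is equi-integrable along these pairs. Proposition \ref{level} and (Y1) give
\[
\iint_{\Om_T}\int\Phi_\la\big(\eta(z)P,\eta(z)K\big)\,d\pi_z\,dz\le0 .
\]
Let $\eta$ converge a.e.\ to the characteristic function of a measurable set $S\subset\Om_T$. By lower semicontinuity, \eqref{Phi-bounds}, Fatou's lemma and $\Phi_\la(0,0)=0$, we get $\iint_S\int\Phi_\la\,d\pi_z\,dz\le0$.

Since $S$ is arbitrary, $\int\Phi_\la\,d\pi_z\le0$ for a.e.\ $z$ and all rational $\la>0$. By left continuity in $\la$ and dominated convergence, we conclude that for a.e.\ $z$
\begin{equation}\label{ym-level}
\int\Phi_\la(P,K)\,d\pi_z\le0\qquad\text{for all }\la>0 .
\end{equation}

\medskip\noindent\textbf{Step 3: gain of integrability.}
Fix a point $z$ at which \eqref{growth}, \eqref{mono}, \eqref{ym-level} and the properties of $\pi_z$ listed above hold. By \eqref{push} and Lemma \ref{algebra}, inequality \eqref{coercive} holds $\pi_z$-a.e.\ with the \emph{constant}
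\[
\Xi=h(z)+|\nabla u(z)|+|\bar\A(z)|^{1/(p-1)} .
\]
Lemma \ref{integrate}, with $\mu=\pi_z$ and $\vt=p$, gives $\int f^p\,d\pi_z<\infty$. By the second bound in \eqref{Phi-bounds}, we may now let $\la\to\infty$ in \eqref{ym-level}. This yields
\begin{equation}\label{divcurl}
\int\ip KP\,d\pi_z\le0 .
\end{equation}

\medskip\noindent\textbf{Step 4: Minty's argument.}
Since $\pi_z$ has barycentre zero, for every $\xi'\in\MM$ we have
\[
0\le\int\ip{\A(z,\xi)-\A(z,\xi')}{\xi-\xi'}\,d\nu_z(\xi)=\int\ip KP\,d\pi_z+\ip{\bar\A(z)-\A(z,\xi')}{\nabla u(z)-\xi'} .
\]
By \eqref{divcurl}, the last term is nonnegative. Take $\xi'=\nabla u(z)-\ve\xi''$ with $\xi''\in\MM$ arbitrary, divide by $\ve$, and let $\ve\searrow0$. This gives $\bar\A(z)=\A(z,\nabla u(z))$.

For $\xi'=\nabla u(z)$, the nonnegative integrand on the left must vanish $\nu_z$-a.e. If $\A$ is strictly monotone, this forces $\nu_z=\delta_{\nabla u(z)}$, and (Y4) applies.
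\end{proof}

\section{Proof of Theorem \ref{thm-exist} and Corollary \ref{cor-initial}}\label{sec7}

\subsection{Existence}\label{sec-exist}

Let $\Xi\in L^q(\Om_T)$ be given by \eqref{Xi}, and define
\[
\B_j(z,\xi)=\begin{cases}\A(z,\nabla g(z)+\xi)+F(z)-G(z)&\text{if }\Xi(z)\le j,\\\Lambda_0|\xi|^{p-2}\xi&\text{if }\Xi(z)>j.\end{cases}
\]
Lemma \ref{lions} applies to $\B_j$. Let $w_j$ be the resulting solution.

The pair $(\nabla w_j,\B_j(\cdot,\nabla w_j))$ satisfies \eqref{coercive} with the function $\Xi$. On $\{\Xi\le j\}$ this is Lemma \ref{algebra} for $\A$. On $\{\Xi>j\}$ it is the same lemma for $\Lambda_0|\xi|^{p-2}\xi$, with $\xi_0=H_0=0$. Proposition \ref{level} and Lemma \ref{integrate} therefore give
\begin{equation}\label{uniform}
\iint_{\Om_T}f\big(\nabla w_j,\B_j(z,\nabla w_j)\big)^q\,dz\le2c_2\iint_{\Om_T}\Xi^q\,dz .
\end{equation}

Put $u_j=g+w_j$ and $H_j=\B_j(\cdot,\nabla w_j)+G$, so that $\pa_tu_j=\dv H_j$. Along a subsequence, $w_j\rightharpoonup w$ in $L^q(0,T;W_0^{1,q})$ and $H_j\rightharpoonup H$ in $L^{q/(p-1)}$. The pair $(w,H-G)$ is admissible, because admissibility is a linear condition.

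On $\{\Xi\le j\}$ we have $H_j-\A(\cdot,\nabla u_j)=F$, and $|\{\Xi>j\}|\to0$. By Proposition \ref{closure}, $H=\A(\cdot,\nabla u)+F$ with $u=g+w$. Thus $u\in\W^q$ is a very weak solution, and Theorem \ref{thm-apriori} gives the estimate. This proves (i).

\subsection{Stability}

In the setting of (ii), put $H_j=\A(\cdot,\nabla u_j)+F_j$. By Theorem \ref{thm-apriori}, a subsequence of $(u_j,H_j)$ converges weakly in $L^q(0,T;W^{1,q})\times L^{q/(p-1)}$ to some $(u,H)$. We have $u-g\in L^q(0,T;W^{1,q}_0)$, and the pair $(u-g,H-G)$ is admissible. By Proposition \ref{closure}, $u$ is a very weak solution.

If $\A$ is strictly monotone, then $\nabla u_j\to\nabla u$ in measure along a further subsequence. Let $\Xi_j$ be given by \eqref{Xi} for the $j$-th data. This sequence converges in $L^q$. By \eqref{psiL}, for $L\ge1$,
\[
\iint_{\{|\nabla(u_j-g_j)|\ge L\}}|\nabla(u_j-g_j)|^q\,dz\le2c_2\iint_{\{\Xi_j>\sqrt L\}}\Xi_j^q\,dz+2c_2L^{-\be/2}\iint_{\Om_T}\Xi_j^q\,dz .
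\]
The right-hand side tends to zero as $L\to\infty$, uniformly in $j$. Vitali's theorem and Poincar\'e's inequality now give strong convergence.\qed

\subsection{Initial values}

Let $\sigma=q/(p-1)$, $X_0=W^{1,q}(\RR^n)$ and $X_1=W^{-1,\sigma}(\RR^n)$. We use the trace theorem of Lions and Peetre \cite[Sec.~1.8.2]{Tri}. It states that the initial values of functions $g\in L^q(0,\infty;X_0)$ with $g_t\in L^\sigma(0,\infty;X_1)$ form the space $(X_0,X_1)_{\theta,\ell}$, where
\[
\theta=\frac{1/q}{1/q+1-1/\sigma}=\frac1{2-\be},\qquad\frac1\ell=\frac{1-\theta}q+\frac\theta\sigma=\frac1{2-\be}.
\]
By \cite[Sec.~2.4.2]{Tri}, this space is $B:=B^{1-2\theta}_{\ell,\ell}(\RR^n)$, the Besov space in Corollary \ref{cor-initial}.

On the finite interval $(0,T)$, the space of initial values is $B+X_0$. Indeed, elements of $X_0$ are initial values of functions constant in time. Conversely, if $\bar g\in X_0$ is the time average of $g$, then $g-\bar g$ is bounded with values in $X_1$. It can therefore be cut off before time $T$, and so $g(0)-\bar g\in B$.

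Now choose $\chi\in C_c^\infty(\Om)$ equal to $1$ near the support of $u_0$. If $u$ is a solution with $u(0)=u_0$, then $\chi u$ is a function of the above type, and so $u_0\in B+X_0$. If $u_0\in B+X_0$, take $g$ of the above type with $g(0)=u_0$, and apply Theorem \ref{thm-exist} to the datum $\chi g\in\W^q$. Finally, $L^{2-\be}(\RR^n)\subset B$ because $1-2\theta<0$.\qed

\section{Non-uniqueness}\label{sec8}

In this section $p\neq2$, $N=1$, and constants may depend on $n,p,\Om,T$. We write $a(\xi)=|\xi|^{p-2}\xi$, both for vectors and for real numbers, and $p'=p/(p-1)$. Put
\[
\omega(\xi,\eta)=\ip{a(\xi+\eta)-a(\xi)}{\eta} .
\]
It is well known that $\omega(\xi,\eta)$ is comparable to $(|\xi|+|\eta|)^{p-2}|\eta|^2$. Treating the cases $|\eta|\le|\xi|$ and $|\eta|>|\xi|$ separately, we get, for $e\in\RR^n$, $\ve>0$ and $1\le q\le p$,
\begin{equation}\label{shifted}
|e||\eta|\le\ve\,\omega(\xi,\eta)+C_\ve|e|^{p'}+|e||\xi|,\qquad|\eta|^q\le C\big(\omega(\xi,\eta)+|\xi|^q+1\big).
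\end{equation}

We first construct two functions whose $p$-Laplacians differ by an error of finite energy, while the functions themselves are at infinite distance in terms of $\omega$. We then remove the error by a correction that is finite in terms of $\omega$.

\begin{proposition}\label{staircase}
On every nonempty bounded open set $\Om\subset\RR^n$ there are bounded functions $U_1,U_2\in\bigcap_{q<p}W_0^{1,q}(\Om)$ and a vector field $E$ such that
\begin{gather}
\dv\big(a(\nabla U_1)-E\big)=\dv a(\nabla U_2)\quad\text{in }\mathcal D'(\Om),\label{st1}\\
\int_\Om\big(|E|^{p'}+|E||\nabla U_1|\big)\,dx<\infty,\label{st2}\\
\int_\Om\omega(\nabla U_1,\nabla U_2-\nabla U_1)\,dx=\infty.\label{st3}
\end{gather}
\end{proposition}

\subsection{The splitting lemma}

We work with triples $(U,W,\vec b)$, where $U$ and $W$ are Lipschitz with compact support in $\Om$, and $\vec b$ is a bounded divergence free vector field. A \emph{box} is a product of $n$ bounded open intervals. A triple has \emph{state} $S=(m,d,y)\in\RR^3$ on a box if
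\[
(\nabla U,\nabla W,\vec b)=(me_1,de_1,ye_1)
\]
there. We identify $S$ with this triple of vectors. The following lemma is the usual lamination construction.

\begin{lemma}\label{split}
Let a triple have state $S=\theta_1S^1+\theta_2S^2$ on a box $R\subset\Om$, where $\theta_1,\theta_2>0$ and $\theta_1+\theta_2=1$. Suppose that $S^1$ and $S^2$ agree either in the third component or in the first two. Let $0<\delta<1$. Then the triple can be modified on a compact subset of $R$, with $U$ and $W$ changing by at most $\delta$, so that, up to a null set, $R$ is the disjoint union of
\begin{itemize}
\item finitely many boxes with state $S^i$, of total measure $(1-\delta)\theta_i|R|$, for $i=1,2$;
\item an exceptional set of measure $\delta|R|$, on which $(\nabla U,\nabla W,\vec b)$ lies within distance $1$ of the segment $[S^1,S^2]$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a box $R'\Subset R$ with $|R'|=(1-\delta)|R|$, and $\chi\in C_c^\infty(R;[0,1])$ with $\chi=1$ on $R'$. Let $\psi:\RR\to\RR^3$ be periodic and Lipschitz, with $\psi(0)=0$ and with $\psi'=S^i-S$ on an interval of relative length $\theta_i$ in each period.

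In the first case, add $\chi(x)\psi_1(x_1)$ to $U$ and $\chi(x)\psi_2(x_1)$ to $W$. In the second case, add $(\pa_2\Theta,-\pa_1\Theta,0,\dots,0)$ to $\vec b$, where $\Theta=\chi(x)\psi_3(x_2)$. As the period, take the corresponding side length of $R'$ divided by a large integer. Then $\psi$ and the terms containing $\nabla\chi$ are uniformly small, and the assertions follow.
\end{proof}

\subsection{The staircase: proof of Proposition \ref{staircase}}

Put $\mathcal N(m,d)=a(m+d)-a(m-d)$, and call a state \emph{exact} if $y=\mathcal N(m,d)$. On a box with an exact state, $\vec b=a(\nabla(U+W))-a(\nabla(U-W))$.

\medskip\noindent\textbf{Step 1: exact states.}
The function $\mathcal N$ is even in $m$, and $\mathcal N(\tau|d|,d)=\mathcal N(\tau,1)\,a(d)$. Moreover, $\mathcal N(0,1)=2$, and $\mathcal N(\tau,1)$ is comparable to $\tau^{p-2}$ for $\tau\ge2$. Suppose that $d\ne0$ and
\begin{equation}\label{kappa}
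y=\kappa\,a(d),\qquad\text{with }\kappa\ge2\text{ if }p>2,\quad\text{and }0<\kappa\le2\text{ if }p<2 .
\end{equation}
By the intermediate value theorem, there is $m$ with
\[
0\le m\le C(\kappa+\kappa^{-1})^{1/|p-2|}|d|
\]
such that both states $(\pm m,d,y)$ are exact. Their midpoint is $(0,d,y)$. This is where $p\neq2$ is used.

\medskip\noindent\textbf{Step 2: the steps of the staircase.}
For $k\ge2$ define
\[
Y_k=2^pk\,2^{k(p-1)}\quad\text{if }p>2,\qquad Y_k=(2^k/k)^{p-1}\quad\text{if }p<2 .
\]
In both cases $Y_{k+1}>Y_k$ and $Y_{k+1}/Y_k\to2^{p-1}$. Consider the states
\begin{align*}
S_k&=(0,-2^k,Y_k),&S_k'&=(0,-2^{k+1},Y_k),\\
D_k&=(0,2^k/k,Y_k),&D_k'&=(0,-2^{k+1},-Y_k/k).
\end{align*}
They satisfy
\begin{equation}\label{splittings}
S_k=\alpha_kS_k'+(1-\alpha_k)D_k,\qquad S_k'=\gamma_kS_{k+1}+(1-\gamma_k)D_k',
\end{equation}
where
\[
\alpha_k=\frac{k+1}{2k+1},\qquad\gamma_k=\frac{(k+1)Y_k}{kY_{k+1}+Y_k}.
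\]
Both decompositions are of the type allowed in Lemma \ref{split}, and
\begin{equation}\label{weights}
\tfrac12\le\alpha_k\le\tfrac23,\qquad\frac{Y_k}{Y_{k+1}}\le\gamma_k<1,\qquad\alpha_k\gamma_k\to2^{-p}.
\end{equation}

The states $D_k$ and $D_k'$ satisfy \eqref{kappa}. For $p>2$ the values of $\kappa$ are $2^pk^p$ and $2$, respectively. For $p<2$ they are $1$ and $2^{1-p}k^{-p}$. By Step 1, each of $D_k$ and $D_k'$ is the midpoint of two exact states that differ only in the first component.

All the states just listed, including $S_{k+1}$, satisfy
\[
|m|+|d|+|y|^{1/(p-1)}\le M_k:=C2^kk^C
\]
for a suitable constant $C\ge1$.

\medskip\noindent\textbf{Step 3: the iteration.}
Choose a box $R_0\Subset\Om$ and $\chi\in C_c^\infty(\Om)$ with $\chi=1$ on $R_0$. Start with
\[
U=0,\qquad W=-4x_1\chi,\qquad\vec b=(\pa_2\Theta,-\pa_1\Theta,0,\dots,0),\quad\text{where }\Theta=Y_2x_2\chi .
\]
This triple has state $S_2$ on $R_0$. Put $Z_1=\Om\setminus R_0$.

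At the beginning of stage $k\ge2$ there are finitely many boxes with state $S_k$, of total measure $\mu_k$. We apply Lemma \ref{split} with $\delta=\delta_k:=2^{-k}M_k^{-p}$ in three rounds:
\begin{enumerate}
\item split the boxes with state $S_k$ according to \eqref{splittings};
\item split the resulting boxes with state $S_k'$ according to \eqref{splittings};
\item split the boxes with states $D_k$ and $D_k'$ into exact states.
\end{enumerate}
If $m=0$ in Step 1, the two exact states coincide, which is allowed in Lemma \ref{split}. Let $Z_k$ be the union of the exceptional sets of this stage, so that $|Z_k|\le3\delta_k|\Om|$. Later stages modify only the boxes with state $S_{k+1}$. Their total measure is
\[
\mu_{k+1}=(1-\delta_k)^2\alpha_k\gamma_k\,\mu_k .
\]
By \eqref{weights} and $\sum_k\delta_k<\infty$,
\begin{equation}\label{mu}
\mu_k=2^{-pk+o(k)}\qquad\text{and}\qquad\mu_k2^kY_k\ge c>0 .
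\end{equation}

\medskip\noindent\textbf{Step 4: the limit.}
In stage $k$, the functions $U$ and $W$ change by at most $3\delta_k$. Their gradients change by at most $CM_k$, and $\vec b$ changes by at most $CM_k^{p-1}$, on a set of measure at most $\mu_k$. By \eqref{mu}, $M_k\mu_k^{1/q}$ decays exponentially for every $q<p$. Hence $U$ and $W$ converge uniformly and in $W_0^{1,q}(\Om)$, and $\vec b$ converges in $L^{q/(p-1)}(\Om)$, for every $q<p$.

Denote the limits by the same letters, and set
\[
U_1=U+W,\qquad U_2=U-W,\qquad E=a(\nabla U_1)-a(\nabla U_2)-\vec b .
\]
Since $\dv\vec b=0$, we have \eqref{st1}.

Because $\mu_k\to0$, almost every point outside $\bigcup_kZ_k$ lies in a box with an exact state, and there $E=0$. On $Z_1$ all fields are bounded. On $Z_k$ with $k\ge2$ we have $|\nabla U_1|+|E|^{1/(p-1)}\le CM_k$. As $\sum_k\delta_kM_k^p<\infty$, this gives \eqref{st2}.

Finally, consider the exact boxes that come from $D_k$. On them
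\[
\omega(\nabla U_1,\nabla U_2-\nabla U_1)=2\ip{\vec b}{\nabla W}=2^{k+1}Y_k/k ,
\]
and their total measure is $(1-\delta_k)^2(1-\alpha_k)\mu_k$. By \eqref{weights} and \eqref{mu}, they contribute at least $c/k$ to the integral in \eqref{st3}. That integral therefore diverges.\qed

\subsection{The parabolic problem: proof of Theorem \ref{thm-nonunique}(i)}

Let $U_1,U_2,E$ be as in Proposition \ref{staircase}, and put
\[
F=\I U_2-t^{p-1}\big(a(\nabla U_1)-E\big)\in\bigcap_{q<p}L^{\frac q{p-1}}(\Om_T).
\]
By \eqref{st1}, the function $tU_2$ is a very weak solution of \eqref{main} with zero initial and boundary values.

To find a second solution, fix $q\in(p-\be_0,p)$ and carry out the construction of Section \ref{sec-exist} with $g=tU_1$, $G=\I U_1$ and $h=0$. It yields a very weak solution $u=tU_1+w$. Since $g$ has zero initial and boundary values, so does $u$. By Theorem \ref{thm-apriori}, $u\in L^\vt(0,T;W_0^{1,\vt})$ for all $\vt<p$. It remains to show that $u\ne tU_2$.

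On $\{\Xi\le j\}$ the approximating field is
\[
\B_j(z,\xi)=a(t\nabla U_1+\xi)-a(t\nabla U_1)+t^{p-1}E+\I(U_2-U_1),
\]
and on $\{\Xi>j\}$ we have $\ip{\B_j(z,\xi)}\xi\ge0$. The field $\I(U_2-U_1)$ is bounded. Hence \eqref{energy} gives
\[
\iint_{\{\Xi\le j\}}\omega(t\nabla U_1,\nabla w_j)\,dz\le\iint_{\{\Xi\le j\}}t^{p-1}|E||\nabla w_j|\,dz+C\iint_{\Om_T}|\nabla w_j|\,dz .
\]
The last integral is bounded by \eqref{uniform}. By \eqref{shifted} and \eqref{st2}, the first integral on the right is at most half of the left-hand side plus a constant. The left-hand side is finite for each $j$, so it is bounded uniformly in $j$.

Since $a$ is strictly monotone, Proposition \ref{closure} gives $\nabla w_j\to\nabla w$ a.e.\ along a subsequence. By Fatou's lemma,
\[
\iint_{\Om_T}\omega(t\nabla U_1,\nabla w)\,dz<\infty .
\]
If $u=tU_2$, this integrand would equal $t^p\omega(\nabla U_1,\nabla U_2-\nabla U_1)$, contradicting \eqref{st3}.\qed

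\subsection{The elliptic problem: proof of Theorem \ref{thm-nonunique}(ii)}

The function
\[
\mathcal D(\xi,\eta)=\tfrac1p|\xi+\eta|^p-\tfrac1p|\xi|^p-\ip{a(\xi)}\eta=\int_0^1\omega(\xi,\tau\eta)\,\frac{d\tau}\tau
\]
is convex in $\eta$ and comparable to $\omega(\xi,\eta)$. On $\bigcap_{q<p}W_0^{1,q}(\Om)$ consider the functional
\[
J(v)=\int_\Om\big(\mathcal D(\nabla U_1,\nabla v)+\ip E{\nabla v}\big)\,dx .
\]
We have $J(0)=0$. By \eqref{shifted} and \eqref{st2}, the integrand is bounded below by $c\,\omega(\nabla U_1,\nabla v)$ minus a fixed integrable function. By \eqref{shifted} again, a minimizing sequence is bounded in every $W_0^{1,q}$ with $q<p$. Convexity and Fatou's lemma give a minimizer $v$, and it satisfies
\[
\int_\Om\omega(\nabla U_1,\nabla v)\,dx<\infty .
\]

For $\phi\in C_c^\infty(\Om)$, the difference quotients of the integrand of $J(v+\ve\phi)$ are dominated by
\[
C_\phi\big((|\nabla U_1|+|\nabla v|+1)^{p-1}+|E|\big)\in L^1(\Om).
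\]
Hence $\dv\big(a(\nabla U_1+\nabla v)-a(\nabla U_1)+E\big)=0$. By \eqref{st1}, the functions $V_1=U_1+v$ and $V_2=U_2$ satisfy $\Delta_pV_1=\Delta_pV_2$. They are different, because $v=U_2-U_1$ would contradict \eqref{st3}.\qed

\end{document}
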